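\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hydrodynamic limit for Wojtkowski's system of falling balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ balls falling on a vertical half-line, which collide elastically with each other and with the floor. Their masses follow a smooth profile that is flat at the floor. When the profile is strictly decreasing, this Hamiltonian system is completely hyperbolic for every $N$. We prove that it has a limit on the Euler scale, for all times and without any noise. The initial configurations may be deterministic, and for independent ones the rate is $N^{-1/2+o(1)}$. The limit is not the Euler system. It is a reversible kinetic equation with a local force quadratic in the velocity, and we show that this equation is globally well posed for large data.
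\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $N$ ball system}

We consider $N$ point masses, called balls, with heights $0\le q_1\le\dots\le q_N$, velocities $u_k$ and masses $m_k$. Between collisions, $\dot u_k=-1$. When $q_k=q_{k+1}$, the two velocities become
\begin{equation}\label{eq:coll}
u_k-\frac J{m_k},\qquad u_{k+1}+\frac J{m_{k+1}},\qquad\text{with}\quad J=\frac{2(u_k-u_{k+1})}{1/m_k+1/m_{k+1}}.
\end{equation}
We call this a collision on bond $k$, with impulse $J$. When $q_1=0$, the velocity $u_1$ is reversed. This is a collision on bond $0$, with impulse $J=2m_1|u_1|$. Balls of positive length give the same system once the lengths are subtracted from the heights.

This model is due to Wojtkowski \cite{Woj}. It is integrable for equal masses. If $m_1>m_2\ge\dots\ge m_N$, Sim\'anyi \cite{Sim} proved that all its Lyapunov exponents, except the two trivial ones, are nonzero almost everywhere. Throughout the paper we take
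\begin{equation}\label{eq:mass}
m_k=m\Bigl(\frac{k-1/2}N\Bigr),\qquad m\in C^3([0,1]),\quad m>0,\quad m(0)=1,\quad m'(0)=0 .
\end{equation}
No smallness or monotonicity is required of $m$. Strictly decreasing profiles, such as $m(s)=1/(1+9s^2)$, give hyperbolic systems for every $N\ge2$. We set
\[
a=m^{1/2},\qquad b=m^{-1/2},\qquad \lambda=-\frac{m'}{2m}=\frac{b'}b .
\]

\begin{defi}
A trajectory is regular if it has finitely many collision times in every bounded interval, none of them equal to $0$, and if each involves a single bond and a positive impulse.
\end{defi}

Almost every initial configuration generates a regular trajectory, see \cite{Woj}. It is convenient to let two colliding balls exchange their labels. This defines $N$ \emph{tracers} $(x_i,v_i)$ that pass through each other. Tracer $i$ is carried by ball $k_i(t)$, and velocities are taken right-continuous. The empirical measure is
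\[
\mu^N_t=\frac1N\sum_k\delta_{(q_k(t),u_k(t))}=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}.
\]

\subsection{About the hydrodynamic limit}

We keep heights and velocities of order one. A typical ball then has of order $N$ collisions per unit time, which is the Euler scaling.

Deriving macroscopic equations from Newton's laws on this scale is a classical open problem. Olla, Varadhan and Yau \cite{OVY} need to add noise. Without noise, limits are known for integrable or linear systems, such as hard rods of equal mass \cite{BDS,Spo} and disordered harmonic chains \cite{BHO}. Deng, Hani and Ma \cite{DHM} reach the fluid equations from hard spheres, in a dilute regime where the number of collisions per particle grows very slowly. For unequal masses, Chernov, Lebowitz and Sinai \cite{CLS} treat one heavy piston in an ideal gas, on a short time interval. Hard points with graded masses have been studied numerically \cite{WPC}, and kinetic equations for slowly varying interactions have been proposed on physical grounds \cite{BAC}. We know of no rigorous limit for graded masses, nor for any hyperbolic system of interacting particles with order $N$ collisions per particle.

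The limit can be guessed as follows. By \eqref{eq:coll}, two tracers that cross with velocities $v$ and $v'$ both receive the kick
\[
\frac{m_k-m_{k+1}}{m_k+m_{k+1}}\,|v-v'|\simeq\frac1N\lambda(k/N)\,|v-v'| .
\]
If $\mu^N_t$ is close to a density $f(t,x,v)$, such crossings occur at rate $N|v-v'|f\,dv'$. This suggests the equation
\begin{equation}\label{eq:K}
\partial_tf+v\,\partial_xf+\partial_v(Ff)=0,\qquad F=-1+\lambda(M)\,\Sigma,\qquad x>0,
\end{equation}
with specular reflection at $x=0$. Here and below,
\begin{gather*}
(\rho,j,e)=\int(1,v,v^2)f\,dv,\qquad M(t,x)=\int_0^x\rho(t,x')\,dx',\\
\Sigma=\int(v-v')^2f(t,x,v')\,dv'=\rho v^2-2jv+e,\qquad Q=\rho e-j^2\ge0 .
\end{gather*}
The same formal argument is used for nearly elastic granular media \cite{MY,BCP}.

\begin{defi}\label{def:strong}
A strong solution on $[0,T]$ is a weakly continuous family of probability densities $f_t$ on $\R_+\times\R$ such that, for some $C,\alpha>0$,
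\begin{equation}\label{eq:gauss}
f_t(x,v)\le Ce^{-\alpha(x+v^2)},
\end{equation}
and such that
\[
\iint\phi(t)f_t-\iint\phi(0)f_0=\int_0^t\!\!\iint(\partial_t\phi+v\partial_x\phi+F\partial_v\phi)f
\]
for all compactly supported Lipschitz functions $\phi$ with $\phi(t,0,v)=\phi(t,0,-v)$.
\end{defi}

We use the same definition for other forces $F$. By \eqref{eq:gauss}, test functions with polynomially growing derivatives are also admissible. The class contains local Maxwellians as well as discontinuous densities.

\subsection{The limit equation in stretched variables}

The force in \eqref{eq:K} is no smoother in $x$ than $f$ itself. We gain a derivative by stretching each length element by the square root of the local mass. Define $\TT_t(x,v)=(y,\eta)$ by
\begin{equation}\label{eq:T}
y=\int_0^xa(M)\,dx',\qquad \eta=a(M)\,v-\int_0^xa'(M)\,j\,dx' .
\end{equation}
Let $g_t$ be the image of $f_t$ under $\TT_t$, so that $g_t\circ\TT_t=f_t/m(M)$. We write $\rho_g,j_g,\Sigma_g,Q_g$ for its moments and $S(t,y)=\int_0^y\rho_g$.

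\begin{lem}\label{lem:stretch}
The map $f\mapsto g$ is a bijection from the strong solutions of \eqref{eq:K} onto those of
\begin{equation}\label{eq:V}
\partial_tg+\eta\,\partial_yg+(E-1)\,\partial_\eta g=0,\qquad E(t,y)=\int_0^y\frac{b''}b(S)\,Q_g\,dy' .
\end{equation}
The inverse of $\TT_t$ is given by \eqref{eq:T} with $(a,f)$ replaced by $(b,g)$.
\end{lem}

This is a one dimensional Vlasov--Poisson equation in which the charge density is quadratic in $g$. The field $E$ is bounded, Lipschitz in $y$, and vanishes at the floor. So \eqref{eq:V} has a flow of characteristics, reflected at $y=0$ (Lemma \ref{lem:flow} below). Their images under $\TT_t^{-1}$ are called the characteristics of \eqref{eq:K}. The coefficient $b''$ measures the distance to the integrable mass families of reflection groups, for which we refer to \cite{Har}.

\subsection{Existence of strong solutions}

\begin{thm}\label{thm:ex}
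Assume \eqref{eq:mass}, and let $f_0$ be a probability density satisfying \eqref{eq:gauss}. For every $T>0$, equation \eqref{eq:K} has a unique strong solution on $[0,T]$ starting from $f_0$.
\end{thm}

\subsection{A stability estimate around strong solutions}

Let $f$ be a strong solution on $[0,T]$, and take a regular trajectory of the balls. Let $(\bar x_i,\bar v_i)$ be the characteristic with the same initial value as tracer $i$, and $(\bar y_i,\bar\eta_i)$ its image under $\TT_t$. Set
\[
\bar\nu_t=\frac1N\sum_i\delta_{(\bar y_i(t),\bar\eta_i(t))},\qquad w(y,\eta)=1+y+\eta^2,\qquad w_i=1+x_i(0)+v_i(0)^2 .
\]
We measure how well the initial configuration samples $f_0$ by
\begin{equation}\label{eq:Delta}
\Delta=N^{-1/2}+\sup\Bigl|\iint\psi\,\one_{\{y+\kappa w\le r\}}\,d(\bar\nu_t-g_t)\Bigr| .
\end{equation}
The supremum is over $t\in[0,T]$, $r\in\R$, $|\kappa|\le\frac12$ and $\psi\in\{1,\eta,|\eta|\}$. This quantity depends only on $f$ and on the initial configuration, and not on the dynamics of the balls.

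\begin{thm}\label{thm:stab}
Assume \eqref{eq:mass} and $\frac1N\sum_iw_i\le\mathcal K$. There are constants $C$ and $\Delta_0>0$, depending only on $m$, $T$, $\mathcal K$ and the constants in \eqref{eq:gauss}, such that if $\Delta\le\Delta_0$, then for all $t\le T$
\[
\max_i\frac{|x_i(t)-\bar x_i(t)|}{w_i}+\frac1N\sum_i\min\bigl(1,|v_i(t)-\bar v_i(t)|\bigr)\le\Delta\,e^{C\sqrt{\log(1/\Delta)}} .
\]
\end{thm}

We comment on the proof.
\begin{itemize}
\item We never count collisions, and we need no independence between colliding balls. In stretched variables, a collision with impulse $J$ changes every velocity by $O(J/N^2)$. The total impulse through a bond is fixed by the balance of momentum, as in Bony's interaction estimate \cite{Bony}.
\item The dynamics depends discontinuously on the positions, through the ranks. We compare ranks using only the bounded density of the limit, as Hauray does for the Vlasov--Poisson equation \cite{Hau}.
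\item Slow tracers bounce on the floor arbitrarily often. Lemma \ref{lem:flow} gives a stability estimate that is uniform in the number of bounces.
\end{itemize}

\subsection{Hydrodynamic limit}

\begin{cor}\label{cor:hydro}
Let $f$ be the solution of Theorem \ref{thm:ex}. For each $N$ take a regular trajectory, and assume that
\[
\mu_0^N\rightharpoonup f_0,\qquad \sup_N\iint(x+v^2)\,d\mu^N_0<\infty .
\]
Then for every $t\ge0$ we have $\mu^N_t\rightharpoonup f_t$ and
\[
\frac1N\sum_km_k\,(1,u_k)\,\delta_{q_k}\rightharpoonup m(M)\,(\rho,j).
\]
If the total energy $\frac1N\sum_km_k(u_k^2/2+q_k)$ converges to $\int m(M)(e/2+x\rho)\,dx$ at time $0$, then the energy density converges as well.
\end{cor}

\begin{itemize}
\item Hyperbolicity does not lead to local equilibrium on this scale. The flow of \eqref{eq:V} preserves area, so every integral $\iint\chi(f/m(M))\,m(M)\,dx\,dv$ is conserved.
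\item The condition $m'(0)=0$ is a real restriction of our method. Without it, an impact on the floor shifts all stretched velocities by about $b'(0)J/N$, and the floor acts as a moving piston. We do not treat that case.
\item Neighbouring masses differ by $O(1/N)$. Our result says nothing about alternating or independent masses of fixed contrast, for which the Euler equations are expected.
\end{itemize}

\subsection{Propagation of chaos}

\begin{cor}\label{cor:chaos}
Let the initial data of the tracers be independent with law $f_0$, the masses being assigned by rank. For all $T,n>0$ there is $C$ such that, with probability at least $1-CN^{-n}$,
\[
\sup_{t\le T}\Bigl(\max_i|x_i-\bar x_i|+\frac1N\sum_i\min\bigl(1,|v_i-\bar v_i|\bigr)\Bigr)\le N^{-1/2}e^{C\sqrt{\log N}} .
\]
\end{cor}

In particular, any fixed number of tracers are asymptotically independent.

\section{Proofs of the main results}

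\subsection{Proof of Lemma \ref{lem:stretch}}\label{sec:stretch}

\noindent{\sl Step 1. A general change of variables.}
To treat both directions at once, let $f$ be a strong solution with force $F=\ell(M)\Sigma+B$, where $\ell$ is continuous and $B(t,x)$ is bounded. Put $\LL=\partial_t+v\partial_x+F\partial_v$. Test functions independent of $v$ give $\partial_tM=-j$, so $M$ is Lipschitz.

If $\psi\in C^1([0,1])$ and $\psi(0)=0$, the test function $\chi(t,x)\psi(M)v$ is admissible whatever the values of $\chi$ at the floor. Since $\int\Sigma f\,dv=2Q$, we obtain, with no boundary term,
\begin{equation}\label{eq:mom}
\partial_t\bigl(\psi(M)j\bigr)+\partial_x\bigl(\psi(M)e\bigr)=(\psi'+2\ell\psi)(M)\,Q+\psi(M)\rho B .
\end{equation}

Let $h$ be $a$ or $b$, evaluated at $M$, and set
\[
y=\int_0^xh\,dx',\qquad R=\partial_ty=-\int_0^xh'j\,dx',\qquad \eta=hv+R .
\]
Since $h'(0)=0$, we may take $\psi=h'$ in \eqref{eq:mom}. It follows that $R$ is Lipschitz, with
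\[
\partial_tR=h'e-\int_0^x\bigl[(h''+2\ell h')Q+h'\rho B\bigr]dx' .
\]
Using $\LL M=v\rho-j$, we get $\LL y=\eta$ and
\begin{equation}\label{eq:Leta}
\LL\eta=(h'+\ell h)\Sigma+hB-\int_0^x\bigl[(h''+2\ell h')Q+h'\rho B\bigr]dx' .
\end{equation}
The map $(t,x,v)\mapsto(t,y,\eta)$ is locally bi-Lipschitz and is the identity at the floor. It preserves the class of test functions and the form of \eqref{eq:gauss}. Hence the image of $f$ is a strong solution with force $\LL\eta$.

\medskip\noindent{\sl Step 2. The two directions.}
Under \eqref{eq:T} we have $S(t,y)=M(t,x)$, $\Sigma_g=a\Sigma$ and $Q_g=Q$. Moreover $\partial_x(bR)=b'(aj+R\rho)$, so that $\int_0^yb'j_g\,dy'=bR$. This gives the formula for $\TT_t^{-1}$, and the argument is symmetric in $a$ and $b$.

Take first $h=a$, $\ell=\lambda=-a'/a$ and $B=-1$. Since $a''+2\lambda a'=-mb''$, formula \eqref{eq:Leta} gives
\[
\LL\eta=-1+\int_0^xm\,b''Q\,dx'=-1+E .
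\]
Conversely, start from a solution $g$ of \eqref{eq:V}, and take $h=b$, $\ell=0$ and $B=E-1$. Integration by parts gives $bB-\int_0^yb'\rho_gB=-1+\int_0^yb''Q_g$. So the new force is $b'\Sigma_g-1=\lambda\Sigma-1$. \qed

\subsection{The pressure}

Let $f$ be a strong solution of \eqref{eq:K}, and let $X(t,\cdot)$ be the generalized inverse of $M(t,\cdot)$. As functions of the rank $s\in[0,1]$, define the mean velocity, the pressure and the momentum above $s$ by
\[
U=\frac j\rho(t,X),\qquad p=m(s)\,\frac Q\rho(t,X),\qquad P(t,s)=\int_s^1mU .
\]
We have $0\le p\le C$, because $Q\le\rho e$. Also
\begin{equation}\label{eq:Ep}
E(t,y)=\int_0^{S(t,y)}b''p\,ds .
\end{equation}
Integrate \eqref{eq:mom} in $x$, with $\psi=m\chi$ and $\chi(0)=0$. Then $\psi'+2\lambda\psi=m\chi'$, and $\chi'$ is arbitrary. Therefore, for almost every $s$,
\begin{equation}\label{eq:bal}
\int_0^tp(\tau,s)\,d\tau=P(t,s)-P(0,s)+t\int_s^1m .
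\end{equation}
The test function $m(M)(v^2/2+x)$ shows that the energy is conserved.

For any $U\in L^1(0,1)$, put $\HH U(s)=a(s)U(s)-\int_0^sa'U$. With $P=\int_s^1mU$, we have $aU=-bP'$ and $a'U=b'P'$. Since $b'(0)=0$, this gives $\HH U=-(bP)'+\int_0^sb''P$. Hence
\begin{equation}\label{eq:inv}
b(s)P(s)=\int_s^1\Bigl(\HH U(s')-\int_0^{s'}b''P\Bigr)ds' .
\end{equation}
When $U$ is the mean velocity, $\HH U$ is the mean stretched velocity:
\begin{equation}\label{eq:meaneta}
\iint_{y>r}\eta\,g_t=\int_{S(t,r)}^1\HH U\,ds .
\end{equation}

\subsection{The bouncing flow}

We unfold the reflection. Let $E(t,y)$ be measurable, odd and $K$-Lipschitz in $y\in\R$, with $|E|\le K$. Consider on $[0,T]$ the system
\begin{equation}\label{eq:ode}
\dot y=\eta,\qquad\dot\eta=-\sgn y+E(t,y).
\end{equation}
The reflected characteristics are the images of its solutions under the folding $(y,\eta)\mapsto(|y|,\eta\sgn y)$. For $z=(y,\eta)$, set
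\[
c=(\eta^2+2|y|)^{1/2},\qquad c_*=\min(c,1),\qquad \iota(z)=(y,c,c_*\eta),
\]
and $\omega(y)=y+|y|^{1/2}\sgn y$. We use the $\ell^1$ norm for $\iota$. Then
\begin{equation}\label{eq:iota}
|y-y'|\le|\iota z-\iota z'|,\qquad \max(c_*,c_*')\,|\eta-\eta'|\le|\iota z-\iota z'| .
\end{equation}
To see the second bound, assume $c'\le c$ and note that $|\eta'|\le1$ whenever $c_*\ne c_*'$.

\begin{lem}\label{lem:flow}
System \eqref{eq:ode} defines an area preserving flow $\Phi_{t,\tau}$ of homeomorphisms that fix the origin. It is locally Lipschitz away from the origin, and $|\dot c|\le|E|$. It depends continuously on $E$ for the weak-$*$ topology, $K$ being fixed. Moreover, with $C=C(K,T)$:
\begin{itemize}
\item[(i)] $|\iota\Phi_{t,\tau}z-\iota\Phi_{t,\tau}z'|\le C\bigl(|\eta-\eta'|+|\omega(y)-\omega(y')|\bigr)$.
\item[(ii)] Let $z=(y,\vartheta)$ be a path on $[0,t]$. Assume that $y$ is Lipschitz with finitely many zeros, that $\vartheta$ is Lipschitz between finitely many jumps, and that
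\[
\dot y=\vartheta+\beta,\qquad d\vartheta=\bigl(-\sgn y+E(\tau,y)\bigr)d\tau+d\xi .
\]
Then
\[
|\iota z(t)-\iota\Phi_{t,0}z(0)|\le C\int_{[0,t]}|d\xi|+C\int_0^t\bigl(1+|y|^{-1/2}\bigr)|\beta|\,d\tau .
\]
\end{itemize}
\end{lem}

\begin{proof}
We have $c\dot c=\eta E$, so $|\dot c|\le|E|\le K\min(1,c^2/2)\le Kc$. Thus $c$ changes at most by a factor $e^{KT}$. Nonzero solutions cross $y=0$ transversally, and a number of times that is bounded when $c$ is bounded below. This gives existence, uniqueness, the local Lipschitz property and the preservation of area.

If $E_n\rightharpoonup E$, the corresponding solutions are equi-Lipschitz. A nonzero limit spends no time on $y=0$, so it solves \eqref{eq:ode}. Hence the flows converge locally uniformly, and we may assume that $E$ is smooth when proving (i).

Let $(\delta y,\delta\eta)$ solve the linearized equation. At a crossing, $\delta y$ is continuous and $\delta\eta$ jumps by $-2\delta y/|\eta|$. The variation of $\iota$ has size comparable to
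\[
n=|\delta y|+|\delta c|+c_*|\delta\eta| .
\]
We claim that $n$ grows at most by a factor $C$. If $c\ge1$ initially, then $n$ is comparable to the Euclidean norm and the number of crossings is bounded, so the claim is clear. Otherwise $c\le e^{KT}$, and we use
\[
G_1=c\,\delta c=\eta\,\delta\eta+\delta y\,\sgn y,\qquad G_2=2y\,\delta\eta-\eta\,\delta y .
\]
Both are continuous at crossings. The identities
\[
c^2\delta y=2yG_1-\eta G_2,\qquad c^2\delta\eta=\eta G_1+G_2\sgn y
\]
show that $n$ is comparable to $(|G_1|+|G_2|)/c$. Between crossings,
\[
\dot G_1=E\,\delta\eta+\eta\,\partial_yE\,\delta y,\qquad \dot G_2=G_1+(2y\,\partial_yE-E)\,\delta y .
\]
Since $|E|\le Kc^2$, both right-hand sides are at most $Ccn\le C(|G_1|+|G_2|)$. Gronwall's lemma proves the claim.

The vector $(0,1)$ has $n\le2$, and the vector $(1,0)$ has $n\le1+|y|^{-1/2}$. Integrating along a vertical and a horizontal segment gives (i).

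For (ii) we use the standard error formula for Lipschitz flows \cite{Bre}. Let $\Gamma(\tau)=\iota\Phi_{t,\tau}z(\tau)$. It is continuous where $z$ is, and by (i) its jumps are at most $C$ times those of $\xi$. Away from the jumps and from the zeros of $y$,
\[
z(\tau+h)-\Phi_{\tau+h,\tau}z(\tau)=\Bigl(\int_\tau^{\tau+h}\beta,\int_\tau^{\tau+h}d\xi\Bigr)+O(h^2).
\]
By (i), $\Gamma$ is locally Lipschitz there, with $|\dot\Gamma|\le C|\dot\xi|+C(1+|y|^{-1/2})|\beta|$ almost everywhere. Integration gives (ii).
\end{proof}

A density is a strong solution of the linear equation with force $E-1$ if and only if it is transported by the folded flow. One direction is the chain rule. For the other, use the test functions $\phi\circ\Phi_{t,\tau}$, with $\phi$ smooth, even, and compactly supported away from the origin.

\subsection{Proof of existence in Theorem \ref{thm:ex}}

By Lemma \ref{lem:stretch} it suffices to solve \eqref{eq:V}, with an initial density $g_0\le C_0e^{-\alpha c^2}$.

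\medskip\noindent{\sl Step 1. Local existence.}
Let $\mathcal E$ be the set of fields on $[0,1/K]$ that satisfy the assumptions of Lemma \ref{lem:flow} with constant $K$. It is convex and weak-$*$ compact. For $E\in\mathcal E$, transport $g_0$ by the flow. Since $|\dot c|\le K$, the result satisfies $g\le C_0e^\alpha e^{-\alpha c^2/2}$. So the field that \eqref{eq:V} associates with $g$, extended as an odd function, belongs to $\mathcal E$ if $K=K(C_0,\alpha,m)$ is large.

This map from $\mathcal E$ to itself is continuous. Indeed, if $E_n\rightharpoonup E$, the flows converge locally uniformly and preserve area. So $g_n(t)\to g(t)$ in $L^1$, with a common Gaussian bound, and the new fields converge pointwise and boundedly. The Schauder--Tychonoff theorem gives a fixed point.

\medskip\noindent{\sl Step 2. Continuation.}
Conservation of energy bounds $P$. By \eqref{eq:Ep} and \eqref{eq:bal},
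\[
\int_0^t\|E(\tau)\|_\infty\,d\tau\le C\int_0^t\!\!\int_0^1p\,ds\,d\tau\le C(1+t),
\]
where $C$ depends only on $m$ and on the energy. Hence $c$ changes by at most $C(1+t)$ along characteristics. The Gaussian bound on $g_t$ is thus uniform on bounded time intervals, and Step 1 can be iterated up to any time. \qed

Uniqueness is proved in Section \ref{sec:cor}. It is not used before that.

\subsection{Proof of Theorem \ref{thm:stab}}

The proof has six steps. We first rewrite the collisions in stretched variables, and express their impulses through the momentum. After estimating the initial errors, we show that each tracer is an approximate characteristic. The last two steps close the estimate.

We take $\Delta$ small and put $\Lambda=\sqrt{\log(1/\Delta)}\ge1$. The numbers $\bar w_i=w(\bar y_i,\bar\eta_i)$ are comparable to $w_i$ on $[0,T]$. We need two consequences of \eqref{eq:gauss}. Splitting the velocities at $|v|=C\Lambda$ gives, for every interval $I\subset[0,1]$,
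\begin{equation}\label{eq:mod}
\int_I\bigl(|U|+|\HH U|\bigr)ds\le C\Lambda(|I|+\Delta).
\end{equation}
Next, for $|\kappa|\le\frac12$ and $\delta>0$,
\begin{equation}\label{eq:nc}
\iint\sqrt w\;\one_{\{|y+\kappa w-r|\le\delta w\}}\,g_t\le C\delta .
\end{equation}
Indeed, in the region $2^n\le w<2^{n+1}$ and for fixed $\eta$, the admissible values of $y$ lie in an interval of length $C2^n\delta$. One then sums over $n$.

\medskip\noindent{\sl Step 1. Stretched variables for the balls.}
Let $a_k=a(k/N)$ and $q_0=u_0=0$. Define
\[
Y_k=\sum_{l=0}^{k-1}a_l(q_{l+1}-q_l),\qquad H_k=\dot Y_k=a_{k-1}u_k-\sum_{l=1}^{k-1}(a_l-a_{l-1})u_l .
\]
Let $U^N$ equal $u_k$ on $(\frac{k-1}N,\frac kN]$. Then $\HH U^N=H_k$ on that interval. Tracer $i$ has stretched variables $y_i=Y_{k_i}$ and $\eta_i=H_{k_i}$, and rank $s_i=k_i/N$. Let $S^N(t,\cdot)$ be the empirical distribution function of the $y_i$. Between collisions, $\dot y_i=\eta_i$ and $\dot\eta_i=-1$.

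Consider a collision on a bond $k\ge1$, and use \eqref{eq:coll}. For the tracers below the colliding pair, $\eta_i$ does not change. For those above it, $\eta_i$ jumps by $\gamma_kJ$, where
\begin{equation}\label{eq:gamma}
\gamma_k=\frac{a_k-a_{k-1}}{m_k}-\frac{a_{k+1}-a_k}{m_{k+1}}=\frac{b''(k/N)}{N^2}+O(N^{-3}).
\end{equation}
Here we used $a'/m=-b'$. Before the collision, $H_k-H_{k+1}=\frac12a_k(1/m_k+1/m_{k+1})J$. So for each of the two colliding tracers, $\eta_i$ jumps by $\gamma_k'J$, where
\begin{equation}\label{eq:gamma2}
\gamma_k'=\frac{a_k-a_{k-1}}{m_k}+\frac{a_k}2\Bigl(\frac1{m_{k+1}}-\frac1{m_k}\Bigr)=O(N^{-2}).
\end{equation}
The term of order $1/N$ vanishes because $a'/m+\frac a2(1/m)'=0$.

At a collision on bond $0$, the lowest tracer is reflected exactly. For the others, $\eta_i$ jumps by $-(a_1-a_0)J/m_1$. This is $O(J/N^2)$, because $a'(0)=0$.

\medskip\noindent{\sl Step 2. The impulses.}
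Let $NI_k(t)$ be the sum of the impulses on bond $k$ up to time $t$. The balance of momentum reads
\[
I_k(t)=\frac1N\sum_{l>k}m_l\bigl(u_l(t)-u_l(0)+t\bigr).
\]
By conservation of energy, $\|U^N\|_{L^2}\le C$. Hence $I_k\le C$ and $|u_k|\le C\sqrt N$.

Let $I^N(t,s)=I_k(t)$ for $s$ in the cell $[\frac kN,\frac{k+1}N)$, and let $\pi^N=\partial_tI^N$. This is a nonnegative measure on $[0,T]\times[0,1]$, with total mass at most $C$. A collision contributes the mass $J/N^2$, spread uniformly on its cell. By Step 1, the jumps of $\eta_i$ other than its own reflections have total size at most $C$. Therefore $|\eta_i|\le C\sqrt{w_i}$.

Define
\[
Z(t,s)=I^N(t,s)-\int_0^tp(\tau,s)\,d\tau,\qquad D(t,s)=\int_s^1m\,(U^N-U).
\]
We write $\|\cdot\|$ for the $L^\infty$ norm in $s$ or in $y$. Comparison with \eqref{eq:bal} gives
\begin{equation}\label{eq:ZD}
\|Z(t)-D(t)+D(0)\|\le C\Delta .
\end{equation}

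Let $\phi$ be bounded on $[0,1]$ and extended by zero, and let $\sigma(t)$ be Lipschitz. Then, as measures in $t$,
\begin{equation}\label{eq:curve}
\Bigl|\,d\int_{s<\sigma(t)}\phi Z\,ds-\int_{s<\sigma(t)}\phi\,\bigl(\pi^N(dt,ds)-p\,dt\,ds\bigr)\Bigr|\le\|\phi\|\,\|Z(t)\|\,|\dot\sigma|\,dt .
\end{equation}
At collision times the left side has no atom. Between them, split an increment into the change of $Z$ at fixed $\sigma$ and the change of $\sigma$ at fixed $Z$.

\medskip\noindent{\sl Step 3. The initial errors.}
At time $0$, the first component of $\TT_0$ is an increasing function of $x$. So \eqref{eq:Delta} bounds the integrals of $1$ and $\eta$ against $\mu_0^N-f_0$ over the sets $\{x\le r\}$. We have $v=b(M)(\eta-R)$, where $b(M)$ and $R$ have bounded variation in $x$. By integration by parts, the corresponding integrals of $v$ are at most $C\Delta$.

Take $r=q_k$, so that $|M(0,r)-k/N|\le\Delta$. With \eqref{eq:mod}, we find
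\[
\sup_s\Bigl|\int_0^s(U^N-U)\Bigr|\le C\Lambda\Delta .
\]
Another integration by parts gives
\begin{equation}\label{eq:init}
\|D(0)\|\le C\Lambda\Delta,\qquad|\eta_i(0)-\bar\eta_i(0)|\le C\sqrt{w_i}\,\Lambda\Delta .
\end{equation}
Moreover $y_i(0)$ and $\bar y_i(0)$ are comparable to $x_i(0)$, and they differ by at most $Cx_i(0)\Delta$. Thus
\begin{equation}\label{eq:init2}
|\omega(y_i(0))-\omega(\bar y_i(0))|\le Cw_i\Delta .
\end{equation}

\medskip\noindent{\sl Step 4. Tracers are approximate characteristics.}
Let $A\ge3$ be a constant to be fixed later, and put
\[
\ep(t)=\Lambda\Delta\,e^{A\Lambda t}.
\]
We take $\Delta_0$ so small that $A^2\Lambda\,\ep(T)\le1$. In Steps 4 and 5, the constants $C$ do not depend on $A$. Assume that for all $\tau\le t$
\begin{equation}\label{eq:boot}
\|S^N(\tau)-S(\tau)\|\le A\ep(\tau),\qquad\|Z(\tau)\|\le A\Lambda\ep(\tau).
\end{equation}
In particular $\int_0^t\|Z\|\le\ep(t)$.

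Let $\sigma_i(\tau)=S(\tau,y_i(\tau))$. This curve is Lipschitz, with $|\dot\sigma_i|\le C\sqrt{w_i}$. By \eqref{eq:boot}, $|s_i-\sigma_i|\le A\ep$, and this also holds for the one-sided limits at collision times. Consider the strip
\[
\mathcal S_i=\{(\tau,s):\ \tau\le t,\ |s-\sigma_i(\tau)|<3A\ep(\tau)\}.
\]
Apply \eqref{eq:curve} with $\phi=1$ to its two boundaries. Since $p$ is bounded,
\begin{equation}\label{eq:strip}
\begin{aligned}
\pi^N(\mathcal S_i)&\le C\int_0^tA\ep+6A\ep(t)\|Z(t)\|+C\int_0^t\|Z\|\bigl(\sqrt{w_i}+A\dot\ep\bigr)\\
&\le C\sqrt{w_i}\,\ep(t).
\end{aligned}
\end{equation}

Now define
\[
\beta_i=\int_0^{\sigma_i}b''Z\,ds,\qquad\vartheta_i=\eta_i-\beta_i .
\]
Since $\sigma_i\le Cy_i$, we have $|\beta_i|\le C\|Z\|\min(1,y_i)$. In particular $\vartheta_i$ is exactly reversed when the tracer hits the floor.

At any other collision, the jump of $\vartheta_i$ is the jump of $\eta_i$ minus $\int_0^{\sigma_i}b''\,\pi^N(\{\tau\},ds)$. By Step 1, it is always $O(J/N^2)$. Suppose that the collision is on a bond $k\ge1$ whose cell is not contained in the strip. Since $A\ep\ge3/N$, the tracer does not take part in it, and lies above the bond exactly when the cell lies below $\sigma_i$. By \eqref{eq:gamma}, the jump of $\vartheta_i$ is then $O(J/N^3)$. The sum of all jumps is therefore at most
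\[
C\pi^N(\mathcal S_i)+\frac CN\bigl(\pi^N([0,T]\times[0,1])+I_0(T)\bigr).
\]
Between collisions, \eqref{eq:curve} and \eqref{eq:Ep} give
\[
|\dot\vartheta_i+1-E(\tau,y_i)|\le C\sqrt{w_i}\,\|Z\| .
\]

Let $z_i$ be the path $(y_i,\vartheta_i)$, unfolded by a change of sign at each of its reflections. Let $\bar z_i$ be the unfolded characteristic. We have shown that $z_i$ satisfies the assumptions of Lemma \ref{lem:flow}(ii), with $\int|d\xi|\le C\sqrt{w_i}\,\ep(t)$ and $(1+y_i^{-1/2})|\beta_i|\le C\|Z\|$. For the initial error we use Lemma \ref{lem:flow}(i), \eqref{eq:init}, \eqref{eq:init2} and $\beta_i(0)=0$. We conclude that
\begin{equation}\label{eq:traj}
|\iota z_i(t)-\iota\bar z_i(t)|\le\delta\,\bar w_i(t),\qquad\text{with}\quad\delta=C\ep(t).
\end{equation}
After decreasing $\Delta_0$, we have $\Delta\le\delta\le\frac12$.

\medskip\noindent{\sl Step 5. Ranks and momentum.}
Suppose that $t$ is not a collision time. By \eqref{eq:traj}, $|y_i-\bar y_i|\le\delta\bar w_i$. So $y_i$ and $\bar y_i$ can lie on different sides of a level $r$ only if $|\bar y_i-r|\le\delta\bar w_i$. This condition involves only the characteristics. By \eqref{eq:Delta} and \eqref{eq:nc},
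\begin{equation}\label{eq:few}
\frac1N\sum_i(1+|\bar\eta_i|)\,\one_{\{|\bar y_i-r|\le\delta\bar w_i\}}\le C\delta .
\end{equation}
It follows that
\begin{equation}\label{eq:Simp}
\|S^N(t)-S(t)\|\le C\ep(t).
\end{equation}

We next prove that
\begin{equation}\label{eq:vel}
\frac1N\sum_i|\vartheta_i-\bar\eta_i|\le C\delta .
\end{equation}
If $\bar y_i\le\delta\bar w_i$, then $\bar y_i\le1+\bar\eta_i^2$, and so $|\vartheta_i|\le C\sqrt{w_i}\le C(1+|\bar\eta_i|)$. These indices are handled by \eqref{eq:few} with $r=0$. For the other indices, $z_i$ and $\bar z_i$ lie on the same side of the axis $y=0$. Then \eqref{eq:iota} gives
\[
|\vartheta_i-\bar\eta_i|\le\frac{\delta\bar w_i}{c_*(\bar z_i)}\le\delta\bar w_i+C\delta\,\bar y_i^{-1/2}\,\one_{\{\delta<\bar y_i\le1\}}.
\]
The fraction of indices with $\bar y_i\le r$ is at most $Cr+\Delta$. So the average of the last term is at most $C\delta(1+\Delta\delta^{-1/2})\le C\delta$. This proves \eqref{eq:vel}.

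Fix $0\le k\le N$ and take $r=Y_k$, with $Y_0=0$. Using \eqref{eq:vel}, \eqref{eq:few}, \eqref{eq:Delta} and \eqref{eq:meaneta}, and then \eqref{eq:Simp} and \eqref{eq:mod}, we get
\[
\frac1N\sum_{k_i>k}\vartheta_i=\int_{S(t,r)}^1\HH U+O(\ep)=\int_{k/N}^1\HH U+O(\Lambda\ep).
\]
Since $|s_i-\sigma_i|\le A\ep$ and $A\ep\|Z\|\le\ep$, we also have
\[
\frac1N\sum_{k_i>k}\beta_i=\int_{k/N}^1\!\int_0^{s'}b''Z+O(\ep)=\int_{k/N}^1\!\int_0^{s'}b''D+O(\ep).
\]
The last equality uses \eqref{eq:ZD} and \eqref{eq:init}. The two left-hand sides add up to $\int_{k/N}^1\HH U^N$. Therefore
\[
\int_{k/N}^1\Bigl(\HH(U^N-U)(s')-\int_0^{s'}b''D\Bigr)ds'=O(\Lambda\ep).
\]
By \eqref{eq:inv}, the left side is exactly $b(k/N)D(t,k/N)$. On each cell, $D$ varies by at most $C\Lambda\Delta$. Using \eqref{eq:ZD} once more, we obtain
\begin{equation}\label{eq:Zimp}
\|D(t)\|+\|Z(t)\|\le C\Lambda\ep(t).
\end{equation}

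\medskip\noindent{\sl Step 6. Conclusion.}
At $t=0$ we have $Z=0$, and \eqref{eq:traj} and \eqref{eq:Simp} follow from Step 3 alone. The function $\|S^N-S\|$ is continuous in time. The function $\|Z\|$ is continuous between collisions, and its jumps are at most $J/N\le C\Delta$. Fix $A$ larger than four times the constants in this bound, in \eqref{eq:Simp} and in \eqref{eq:Zimp}. Then \eqref{eq:boot} holds at time $0$ and cannot fail for a first time. So all the estimates above hold on $[0,T]$. From now on $C$ may depend on $A$.

It remains to return to the physical variables. We have
\[
x_i=\int_0^{y_i}b(S^N)\,dy,\qquad\bar x_i=\int_0^{\bar y_i}b(S)\,dy,
\]
so that $|x_i-\bar x_i|\le Cw_i\ep$. Put $\bar s_i=S(t,\bar y_i)$. Then $|s_i-\bar s_i|\le Cw_i\ep$, and
\[
v_i=b(s_i)\Bigl(\eta_i+\int_0^{s_i}a'U^N\Bigr),\qquad\bar v_i=b(\bar s_i)\Bigl(\bar\eta_i+\int_0^{\bar s_i}a'U\Bigr).
\]
Since $a'(U^N-U)=b'\partial_sD$, estimates \eqref{eq:Zimp} and \eqref{eq:mod} give, away from collision times,
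\[
|v_i-\bar v_i|\le C|\vartheta_i-\bar\eta_i|+Cw_i^{3/2}\Lambda\ep .
\]
By \eqref{eq:Delta} with $\kappa=\frac12$, all but $C\Delta N$ indices satisfy $w_i\le C\Lambda^2$. With \eqref{eq:vel}, we get
\[
\frac1N\sum_i\min(1,|v_i-\bar v_i|)\le C\Lambda^4\ep(T).
\]
This bound extends to collision times. Indeed a collision changes at most two of the $v_i$, and at most $C\Delta N$ characteristics are on the floor at any time. Since $C\Lambda^4\ep(T)\le\Delta e^{C'\Lambda}$, the theorem follows. \qed

\subsection{Proof of the corollaries and of uniqueness}\label{sec:cor}

\noindent{\sl Step 1. Proof of Corollary \ref{cor:hydro}.}
Let $f$ be any strong solution starting from $f_0$. We show that $\Delta\to0$. It suffices to consider a fixed $\psi$ and parameters $(t_N,r_N,\kappa_N)$ converging to some $(t,r,\kappa)$, with $r\in[-\infty,\infty]$.

View the integrands in \eqref{eq:Delta} as functions $G_N$ of the initial point, and let $G$ be the one with the limiting parameters. Then $G_N(\zeta_N)\to G(\zeta)$ whenever $\zeta_N\to\zeta$, unless the characteristic from $\zeta$ satisfies $y=0$ or $y+\kappa w=r$ at time $t$. These exceptional points form an $f_0$-null set. Also $|G_N|\le C(1+x+v^2)^{1/2}$, and this bound is uniformly integrable. So $\int G_N\,d\mu_0^N$ and $\int G_Nf_0$ both tend to $\int Gf_0$. Hence $\Delta\to0$.

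The flow of characteristics at time $t$ is continuous outside a null set. So the empirical measure of the $(\bar x_i(t),\bar v_i(t))$ converges to $f_t$. Theorem \ref{thm:stab} then gives $\mu_t^N\rightharpoonup f_t$.

Since $M(t,\cdot)$ is continuous, $\max_k|m_k-m(M(t,q_k))|\to0$. With the energy bound, this gives the convergence of the mass and momentum densities. The energy densities are nonnegative, so their weak limit points dominate $m(M)(e/2+x\rho)$. If the total energies converge at time $0$, they do so at time $t$ by conservation, and the energy densities converge.

\medskip\noindent{\sl Step 2. Uniqueness in Theorem \ref{thm:ex}.}
An infinite independent sample from $f_0$ almost surely gives a sequence of regular trajectories that satisfies the assumptions of Corollary \ref{cor:hydro}. By Step 1, their empirical measures converge to every strong solution starting from $f_0$. So there is only one.

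\medskip\noindent{\sl Step 3. Proof of Corollary \ref{cor:chaos}.}
The weights $w_i$ have an exponential moment. Outside an event of probability $CN^{-n}$, we thus have $\frac1N\sum_iw_i\le C$ and $\max_iw_i\le C\log N$.

Take a grid of mesh $1/N$ in $[0,T]\times[-N,N]\times[-\frac12,\frac12]$. Given $(t,r,\kappa)$, let $(t',r',\kappa')$ be a nearest grid point. As functions of the initial point, the two integrands in \eqref{eq:Delta} differ by at most $C\sqrt w\,(N^{-1}+\one_B)$. Here $B$ is the set where, at time $t'$,
\[
|y+\kappa'w-r'|\le Cw/N,\qquad\text{or}\quad y\le Cw/N,\qquad\text{or}\quad w\ge N/C .
\]
The second case accounts for a bounce between $t$ and $t'$, and the third for $|r|>N$. This majorant depends only on the grid point, and by \eqref{eq:nc} its expectation is at most $C/N$.

There are $O(N^4)$ grid integrands and majorants. All are bounded by the sub-Gaussian variable $C\sqrt w$. Hoeffding's inequality for sub-Gaussian variables and a union bound give $\Delta\le C\sqrt{\log N/N}$, with probability at least $1-CN^{-n}$. Since $\Delta\ge N^{-1/2}$, Theorem \ref{thm:stab} gives the result. \qed

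\end{document}
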